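# Well-posedness of the Stokes equations with moving contact points and no-slip boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a two-dimensional Stokes drop with surface tension and gravity that adheres to a flat wall and meets it at the contact angle $\pi$. We prove that this free boundary problem is locally well-posed with moving contact points. No slip, no law for the contact velocity and no smallness of the data are assumed. The dissipation is finite, and all advancing and receding velocities occur. We also construct drops that roll steadily down a slightly inclined wall, determine their speed to first order, and prove that they are exponentially stable.

The main difficulty is that the singular exponent of the free surface at a contact point depends on the unknown velocity of that point. We overcome it with logarithmic coordinates on the set of shapes, in which the problem becomes a fully nonlinear parabolic equation on a fixed pair of Hilbert spaces.

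## 1. Introduction

This paper concerns a viscous drop $\Omega(t)\subset\{y>0\}$ that wets the segment $(a(t),b(t))$ of the wall $\{y=0\}$ and evolves according to

$$
\begin{aligned}
-\Delta u+\nabla p=\mathbf g,\qquad \operatorname{div}u&=0 &&\text{in }\Omega(t),\\
u&=0&&\text{on }(a(t),b(t)),\\
(2\nabla^{s}u-pI)n&=-\kappa n&&\text{on }\Gamma(t),\\
\mathcal V&=u\cdot n&&\text{on }\Gamma(t).
\end{aligned}\tag{1.1}
$$

The free surface $\Gamma(t)=\partial\Omega(t)\cap\{y>0\}$ has outer normal $n$, curvature $\kappa$ and normal velocity $\mathcal V$. The symmetric gradient is denoted by $\nabla^s u$, and the constant vector $\mathbf g$ is gravity. Viscosity, surface tension and the area of the drop are scaled to one. We treat the non-wetting case, in which the contact angle at $a$ and $b$ is $\pi$.

### 1.1. Motivation

Huh and Scriven [HS] found that a wedge of fluid moving over a wall without slip dissipates energy at an infinite rate. The mathematical theory of moving contact lines has therefore been built on Navier slip. For slip combined with a dynamic law for the angle, see [GT, TW, Ya] and the three-dimensional a priori estimates in [GTY]. With a fixed angle in view, Bravin, Gnann, Knüpfer, Masmoudi, Roodenburg and Sauer [BG+] developed a weighted theory for the Stokes equations on a wedge. Gnann, Knüpfer, Lam, Masmoudi and Sauer [GK+] then solved the free boundary problem for small angles and small compatible data.

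The paradox has one exception. At the angle $\pi$ the surface can roll onto the wall, or off it, with finite dissipation. Benney and Timson [BT] constructed a formal local solution in which the height at distance $s$ from the contact point is proportional to $s^{1+\gamma}$, where

$$\tan(\pi\gamma)=-2V\tag{1.2}$$

and $V$ is the advancing velocity. Pukhnachev and Solonnikov [PS] analysed the corner asymptotics. Solonnikov [S1, S2] solved stationary and quasistationary problems of this type, such as the filling or drying of a capillary.

The local analysis leaves $V$ undetermined, and Ngan and Dussan [ND] objected to it on this ground. Benilov and Vynnycky [BV] replied, within a formal lubrication approximation, that the global flow determines $V$; their reduced model is studied in [Pe]. Rolling drops were described by Mahadevan and Pomeau [MP], observed in [RQ], and analysed asymptotically in [YS]. To our knowledge, well-posedness of the initial value problem (1.1) with moving contact points has remained open.

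We prove it here. The velocities are determined by the requirement that the vertical fluid velocity contain no term of order $s^{1/2}$ at either contact point.

There are two obstacles. First, by (1.2) the exponent $\gamma$ varies in time and is as unknown as $V$. The singularity therefore cannot be described by a fixed list of singular functions, as it is in [BG+, GK+]. Secondly, the condition that selects $V$ is a nonlinear constraint whose derivative is unbounded on the space containing the time derivative of the shape. We write the tangent angle in the form $(\partial^2-\frac14)e^{L}$ near a contact point, in a variable comparable to $\log(1/s)$. The exponent then becomes the slope of $L$ at infinity, while the operator $\partial^2-\frac14$ removes the unbounded part of the constraint. The equation for $L$ is smooth and parabolic.

Several tools are classical. Goursat functions and their reflection across a straight boundary come from plane elasticity [Mu], and conformal maps were used for capillary Stokes flow by Hopper [Ho]. Difference equations in the Mellin variable are familiar from corner problems, see [BF]. The abstract parabolic theory is taken from [Lu]. Exponents depending on a velocity also occur in the obstacle problem with critical drift [FR].

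### 1.2. Weighted Sobolev spaces and main results

We identify $\mathbb R^2$ with $\mathbb C$. Fix smooth functions $\chi_\pm\ge0$ on $\mathbb R$ with $\chi_++\chi_-=1$ and $\chi_-(\xi)=\chi_+(-\xi)$, such that $\chi_+$ vanishes exactly on $(-\infty,-1]$. Weights are pairs $\nu=(\nu_-,\nu_+)$. Inequalities between pairs are meant componentwise, and a number stands for a pair with equal entries. Put

$$E_\nu=\exp(\nu_-\xi\chi_--\nu_+\xi\chi_+),\qquad H^j_\nu=E_\nu H^j(\mathbb R),\qquad \widetilde H^j_\nu=H^j_\nu\oplus\operatorname{span}\{\chi_-,\chi_+\},$$

the last for $\nu\geq0$. Thus $E_\nu=e^{-\nu_\pm|\xi|}$ for $\pm\xi\ge1$. A prime or $\partial$ denotes differentiation in $\xi$.

We describe a drop by the tangent angle of its surface in a conformal parameter. For real $\theta\in H^2_\varepsilon$ with $\varepsilon>0$, let $\vartheta=\pi(\chi_--\chi_+)+\theta$. On the strip $\Sigma=\{0<\operatorname{Im}w<\pi\}$ define $\omega$ by the Schwarz–Christoffel formula

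$$\omega'(w)=\rho\exp\Big(\frac1\pi\int_{\mathbb R}\log\cosh\Big(\frac{w-\eta}2\Big)\,\vartheta'(\eta)\,d\eta\Big),\qquad \omega(-\infty)=0,\tag{1.3}$$

where $\rho>0$ is fixed by $\int_\Sigma|\omega'|^2=1$. The real axis is mapped onto a segment $(0,\ell)$. We write

$$Z(\xi)=\omega(\xi+i\pi)=x+iy,\qquad J=|Z'|,\qquad \tau=Z'/J=e^{i\vartheta},\qquad n=i\tau .$$

We call $\theta$ *embedded* if $Z$ is injective and $y>0$. In that case $\omega$ maps $\Sigma$ conformally onto a $C^1$ domain $\Omega_\theta$ of area one with both contact angles equal to $\pi$. The distance from $Z(\xi)$ to the nearer contact point is comparable to $e^{-|\xi|}$. Translating $\vartheta$ does not change the drop. We remove this freedom by calling $\theta$ *normalized* if $\int\theta\,d\xi=0$.

For a pair $0<\alpha<\frac12$, let $\mathcal A_\alpha$ be the set of embedded $\theta$ of the form

$$\theta=E_\gamma\,(A_+\chi_+-A_-\chi_-+h),\qquad A_\pm>0,\quad h\in H^3_\alpha,\quad 1<\gamma+\alpha<\tfrac32 .\tag{1.4}$$

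The coordinates $(A,\gamma,h)$ identify $\mathcal A_\alpha$ with an open subset of $\mathbb R^4\times H^3_\alpha$ (Lemma 2.3). Distance and smoothness in $\mathcal A_\alpha$ refer to these coordinates. Near the contact points the height of the surface is asymptotic to a positive multiple of $s^{1+\gamma_\pm}$. Every pair $\frac12<\gamma<\frac32$ is allowed for a suitable $\alpha$.

For $\theta\in\mathcal A_\alpha$, the first three lines of (1.1) have a unique weak solution $(u,p)\in H^1\times L^2$ in $\Omega_\theta$. We shall see that its vertical component satisfies

$$u_2(Z(\xi))=\tfrac1\pi K_\pm e^{-|\xi|/2}+o(e^{-|\xi|/2})\qquad\text{as }\xi\to\pm\infty .\tag{1.5}$$

The numbers $K_\pm=K_\pm(\theta,\mathbf g)$ correspond to the stress intensity factors of an opening crack. We call $\theta$ *compatible* if $K_+=K_-=0$.

**Definition 1.1.** A *solution* on $[0,T]$ is a pair $(a,\theta)$ with $a\in C^1([0,T])$ and
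$$\theta\in C([0,T];\mathcal A_\alpha)\cap C^1([0,T];H^2_\varepsilon)\quad\text{for some }\varepsilon>0,$$
such that $\theta(t)$ is normalized and $\Omega(t)=a(t)+\Omega_{\theta(t)}$ satisfies (1.1) with $(u,p)\in H^1\times L^2$ at every time. Here $b=a+\ell$.

The definition imposes no relation between $\gamma$ and the motion of the contact points.

**Theorem 1.2 (Well-posedness).** *Let $\mathbf g\in\mathbb R^2$ and $0<\alpha<\frac12$, and let $\theta_0\in\mathcal A_\alpha$ be normalized.*

1. *A solution with initial value $(0,\theta_0)$ exists on some interval $[0,T]$, $T>0$, if and only if $\theta_0$ is compatible.*
2. *The solution is unique. The time $T$ can be chosen locally uniformly in the compatible datum, and $\theta\in C([0,T];\mathcal A_\alpha)$ depends continuously on it.*
3. *Every solution is compatible at all times, and*
$$\dot a=\tfrac12\tan(\pi\gamma_-),\qquad \dot b=-\tfrac12\tan(\pi\gamma_+).\tag{1.6}$$

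For $\mathbf g=(0,-g)$ with $g>0$ there is a convex drop at rest, given explicitly in Section 7. We denote it by $\Omega_e$, its surface by $\Gamma_e$, and its normalized angle by $\theta_e$. Let

$$\mathcal D=\inf\Big\{2\int_{\Omega_e}|\nabla^s\mathbf w|^2:\ \mathbf w\in H^1,\ \operatorname{div}\mathbf w=0,\ \mathbf w=0\text{ on the wall},\ \mathbf w\cdot n=n_1\text{ on }\Gamma_e\Big\}.$$

**Theorem 1.3 (Rolling drops).** *Let $g>0$ and $0<\alpha<\frac12$. Then $0<\mathcal D<\infty$, and the following holds for $\mathbf g=(g_1,-g)$ with $|g_1|$ sufficiently small.*

1. *There is a solution $(\bar Vt,\bar\theta)$ with constant shape. The pair $(\bar V,\bar\theta)\in\mathbb R\times\mathcal A_\alpha$ depends smoothly on $g_1$, equals $(0,\theta_e)$ at $g_1=0$, and*
$$\bar V=g_1/\mathcal D+O(g_1^2).$$
2. *There are $\delta,c,C>0$ with the following property. If $\theta_0$ is normalized and compatible and $\operatorname{dist}(\theta_0,\bar\theta)<\delta$, then the solution exists for all $t\ge0$ and*
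$$\operatorname{dist}(\theta(t),\bar\theta)+|\dot a(t)-\bar V|+|\dot b(t)-\bar V|\le Ce^{-ct}\operatorname{dist}(\theta_0,\bar\theta).$$

**Corollary 1.4 (All velocities occur).** *Let $\mathbf g$ be as in Theorem 1.3. The compatible shapes form a nonempty submanifold of codimension two in $\mathcal A_\alpha$. For every $(V_-,V_+)\in\mathbb R^2$ there is a solution, for a suitable $\alpha$, with $\dot a(0)=V_-$ and $\dot b(0)=V_+$.*

**Remark 1.5.** The interval $\frac12<\gamma<\frac32$ is the full branch of (1.2) through the exponent $\gamma=1$ of the drop at rest. The inequality $\gamma>\frac12$ says that the curvature is square integrable. Uniqueness is asserted in the class of Definition 1.1; we make no claim about other branches of (1.2).

### 1.3. Outline

Section 2 contains the tools. In Section 3 we state five propositions and deduce the main results from them. The propositions concern the Stokes flow in a given drop (Section 4), the evolution equation and its logarithmic coordinates (Section 5), the parabolicity of the linearization (Section 6), and the drop at rest (Section 7).

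## 2. Preliminaries

We use the following standard facts without comment.

- For $j\ge1$, multiplication maps $H^j_\nu\times H^j_{\nu'}$ to $H^j_{\nu+\nu'}$, and composition with a smooth function is a smooth map of $\widetilde H^j_\nu$.
- The embedding $H^j_\nu\subset H^{j'}_{\nu'}$ is compact if $j>j'$ and $\nu>\nu'$.
- If $h'\in H^j_\nu$, then $h\in\widetilde H^{j+1}_\nu$ when $\nu>0$, and $h\in H^{j+1}_\nu$ when $\nu<0$. This is Hardy's inequality.

A *cut-off* is a smooth function that is constant near each of $\pm\infty$. Fréchet derivatives are denoted by $\mathrm d$ and first variations by $\delta$.

### 2.1. Convolution operators

Define

$$\mathcal Ch=\frac1{2\pi}\,\mathrm{p.v.}\!\int\coth\Big(\frac{\xi-\eta}2\Big)h(\eta)\,d\eta,\qquad \mathcal Sh=\frac1{2\pi}\,\mathrm{p.v.}\!\int\frac{h(\eta)\,d\eta}{\sinh\frac{\xi-\eta}2},\qquad \mathcal Gh=-\int e^{-|\xi-\eta|/2}h(\eta)\,d\eta .$$

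By the *symbol* of a convolution operator we mean the factor by which it multiplies $e^{-\lambda\xi}$. For $|\operatorname{Re}\lambda|<\frac12$, the symbols of $\mathcal S$ and $\mathcal G$ are $\tan\pi\lambda$ and $(\lambda^2-\frac14)^{-1}$. In particular $\mathcal G$ inverts $\partial^2-\frac14$.

The operator $P=\frac12(1-i\mathcal S)$ multiplies $e^{ik\xi}$ by $(1+e^{2\pi k})^{-1}$. Let $Q=P^{1/2}$, and let $\Pi$ be the projection onto negative frequencies. Finally put

$$M_\pm h=\int e^{\pm\xi/2}h\,d\xi,\qquad e_\pm=\chi_\pm e^{\mp\xi/2},$$
$$\mathcal S^\circ=\mathcal S-\tfrac1\pi(e_+M_+-e_-M_-),\qquad P^\circ=\tfrac12(1-i\mathcal S^\circ),\qquad \mathcal G^\circ=\mathcal G+e_+M_++e_-M_- .$$

An operator is *smoothing* if it maps $H^{-j}(\mathbb R)$ to $H^j(\mathbb R)$ for every $j$.

**Lemma 2.1.** *Let $j\ge0$.*

1. *For $0<\nu<1$, $\mathcal C$ maps $H^j_\nu$ to $\widetilde H^j_\nu$, and $\mathcal Ch(\pm\infty)=\pm\frac1{2\pi}\int h$.*
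2. *For $|\nu|<\frac12$, the operators $\mathcal S,P,Q$ are bounded on $H^j_\nu$, and $\mathcal G$ maps $H^j_\nu$ to $H^{j+2}_\nu$. For $\frac12<\nu<\frac32$ the same holds for $\mathcal S^\circ,P^\circ$ and $\mathcal G^\circ$. The conjugates $E_\nu^{-1}(\cdot)E_\nu$ depend smoothly on $\nu$. Those of $P,Q,P^\circ$ differ from $\Pi$ by smoothing operators.*
3. *On $\{\xi\ge1\}$, $\mathcal S^\circ$ agrees with the convolution operator with symbol $\tan\pi\lambda$ on $\frac12<\operatorname{Re}\lambda<\frac32$. For $\frac12<\gamma<\frac32$ and $\nu<\frac32$,*
$$\mathcal S^\circ(\chi_\pm E_\gamma)\mp\tan(\pi\gamma_\pm)\chi_\pm E_\gamma\in H^j_\nu,$$
*with smooth dependence on $\gamma$.*
4. *For $e\in\widetilde H^3_0$ and $j\le3$, the commutators $[\mathcal S,e]$ and $[\mathcal S^\circ,e]$ are compact on the spaces in (2).*

*Proof.* Call a kernel negligible if it is smooth and all its derivatives are $O(e^{-c|\xi-\eta|})$ for some $c>0$. By Schur's test such a kernel defines a smoothing operator. Conjugation multiplies a kernel by $E_\nu(\eta)/E_\nu(\xi)$.

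For $\xi\geq1$ the kernel of $\mathcal S^\circ$ is
$$\frac{e^{-(\xi-\eta)}}{2\pi\sinh\frac{\xi-\eta}2}.\tag{2.1}$$
This is $O(e^{-3(\xi-\eta)/2})$ for $\eta<\xi-1$ and $O(e^{(\eta-\xi)/2})$ for $\eta>\xi+1$. The region $\xi\le-1$ is symmetric. For $|\xi|\le1$ the kernel is $O(e^{|\eta|/2})$ away from the diagonal.

Hence, for $\frac12<\nu<\frac32$, the conjugated kernel is the sum of a negligible kernel and a fixed smooth truncation of $1/(\pi(\xi-\eta))$. In their respective ranges of $\nu$, the same holds for $\mathcal S$ and for $\mathcal C-\frac1{2\pi}(\chi_+-\chi_-)\int$. The truncated kernel defines the Hilbert transform up to a smoothing operator.

The symbol of $Q-P$ is holomorphic in $|\operatorname{Re}\lambda|<\frac12$ and decays exponentially on vertical lines, so its conjugated kernel is negligible. For $\mathcal G$ and $\mathcal G^\circ$, use Schur's test and $(\partial^2-\frac14)\mathcal G=1$. Derivatives in $\nu$ only add factors of polynomial growth in $|\xi-\eta|$. This proves (1) and (2).

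The symbol of (2.1) is $\tan\pi(\lambda-1)=\tan\pi\lambda$. The function $e^{-\gamma_+\xi}-\chi_+E_\gamma$ is supported in $\{\xi\le1\}$, so its convolution with (2.1) is $O(e^{-3\xi/2})$ at $+\infty$. At $-\infty$ the kernel bounds give $\mathcal S^\circ(\chi_+E_\gamma)=O(e^{-3|\xi|/2})$. Both estimates persist under differentiation in $\xi$ and $\gamma$. Together with reflection, this gives (3).

If $e$ is a cut-off, the conjugated commutators have Schwartz kernels. Statement (4) follows by density. ∎

The next lemma is the usual smoothing property of Hankel operators.

**Lemma 2.2.** *Let $j\geq2$ and $|\nu'|<\frac12$. Let $\mathcal P\in\{P,Q\}$ if $|\nu+\nu'|<\frac12$, and $\mathcal P=P^\circ$ if $\frac12<\nu+\nu'<\frac32$. Then*
$$\|\mathcal P\partial(q\,\overline{Qh})\|_{H^{j-1}_{\nu+\nu'}}\le C\|q\|_{H^j_\nu}\|h\|_{H^{3/4}_{\nu'}} .$$

*Proof.* Conjugate by the weights and apply Lemma 2.1(2). Terms containing a smoothing operator are bounded directly. It remains to bound $\Pi(q\,\overline{\Pi h})$ in the unweighted space $H^j$. The output frequency $k$ is negative and the frequency $l$ of $\overline{\Pi h}$ is positive. The frequency $k-l$ of $q$ therefore satisfies $|k|\le|k-l|$. Young's inequality gives the bound $C\|q\|_{H^j}\|\hat h\|_{L^1}\le C\|q\|_{H^j}\|h\|_{H^{3/4}}$. ∎

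### 2.2. The conformal map

For real $h\in H^1_\varepsilon$, the Schwarz integral
$$\mathsf Sh(w)=\frac1{2\pi}\int\tanh\Big(\frac{w-\eta}2\Big)h(\eta)\,d\eta$$
is bounded and holomorphic in $\Sigma$ and continuous up to the boundary. It is real on $\mathbb R$ and equals $\mathcal Ch+ih$ on $\mathbb R+i\pi$. A bounded holomorphic function with these imaginary parts is unique up to a real constant. From (1.3) and $\int\vartheta'=-2\pi$ we obtain

$$\omega''/\omega'=\mathsf S\vartheta',\qquad |\omega'(w)|\asymp e^{-|\operatorname{Re}w|},\qquad \delta\log\omega'=\mathsf S\,\delta\theta+\text{a real constant}.\tag{2.2}$$

**Lemma 2.3.** *Let $j\geq2$, $0<\sigma<1$ and $\nu\geq\sigma$. The following are smooth functions of $\theta\in H^j_\nu$:*
$$\log(J/E_1)\in\widetilde H^j_\sigma,\qquad Z\in\widetilde H^{j+1}_\sigma,\qquad y\in H^{j+1}_{1+\nu},\qquad q:=2iy/\overline{Z'}\in H^j_\nu .$$
*Let $\theta_0$ be embedded and $R$ large. Then every $\theta$ sufficiently close to $\theta_0$ that satisfies $\pm\theta>0$ for $\pm\xi\ge R$ is embedded. In particular, $\mathcal A_\alpha$ is open in the coordinates (1.4).*

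*Proof.* We have $(\log J)'=\mathcal C\vartheta'\in\widetilde H^{j-1}_\sigma$, with limits $\mp1$ at $\pm\infty$. This gives the claims on $J$ and $Z$. Next, $y'=J\sin\vartheta\in H^j_{1+\nu}$, and $y(\pm\infty)=0$ by (2.2). This gives the claims on $y$ and $q$. The normalizing factor $\rho$ is smooth because the area equals $\int yx'\,d\xi$.

In the parameter $\tanh(\xi/2)\in[-1,1]$, the curve $Z$ is a regular $C^1$ arc depending continuously on $\theta$. Injectivity is therefore stable, and so is $y>0$ on $[-R,R]$. Outside this interval, $y>0$ follows from $y'=-J\sin\theta$. ∎

For $N\in H^3_\varepsilon$ and $c\in\mathbb R$ put
$$\mathcal T(N,c)=J^{-1}(JN)'+(\mathcal CN+c)\,\vartheta' .$$

**Lemma 2.4.** *Let $0<\varepsilon<\frac12$, $\theta\in H^3_\varepsilon$ and $\delta\theta\in H^2_\varepsilon$. Define $N$ by $JN=(\delta Z-\frac{\delta\ell}{\ell}Z)\cdot n$.*

1. *We have $\delta\theta=J^{-1}(JN)'+G_1\vartheta'$ with $\|G_1\|_\infty\le C\|\delta\theta\|_{H^2_\varepsilon}$, locally uniformly in $\theta$.*
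2. *If $N\in H^3_\varepsilon$, then $\delta\theta=\mathcal T(N,c)$ for some $c$.*
3. *If $\delta\theta=\mathcal T(\tilde N,c)$ with $\tilde N\in H^3_\varepsilon$, then $N=\tilde N$.*

*Proof.* The function $\delta\omega-\frac{\delta\ell}\ell\omega$ vanishes at both ends of $\Sigma$, and its derivative is $O(|\omega'|)$ by (2.2). Hence $G=(\delta\omega-\frac{\delta\ell}\ell\omega)/\omega'$ is bounded. It is real on $\mathbb R$ and has boundary values $G_1+iN$ on $\mathbb R+i\pi$. Taking imaginary parts there in
$$(\omega'G)'/\omega'=\delta\log\omega'-\delta\ell/\ell$$
gives (1). In case (2) we have $G=\mathsf SN+c$.

In case (3), let $\tilde G=\mathsf S\tilde N+c$. The function $(\omega'(G-\tilde G))'/\omega'$ is bounded and real on both boundary lines, hence constant. Thus $\omega'(G-\tilde G)=c_0+c_1\omega$. The left side vanishes at both ends, so $c_0=c_1=0$. ∎

For an embedded shape, the divergence theorem and the fixed area give

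$$\int_\Gamma n_1\,ds=\int_\Gamma u\cdot n\,ds=\int_\Gamma\delta Z\cdot n\,ds=0,\qquad\int_\Gamma Z\cdot n\,ds=2,\qquad\int_\Gamma xn_1\,ds=1.\tag{2.3}$$

Here $u$ is any divergence-free field vanishing on the wall.

### 2.3. Fully nonlinear parabolic equations

Let $\mathbb D\subset\mathbb X$ be Hilbert spaces with dense embedding. A bounded operator $\mathcal L:\mathbb D\to\mathbb X$ is *sectorial* if, for all complex $\mu$ with sufficiently large real part, $\mu-\mathcal L$ is bijective and
$$|\mu|\|h\|_{\mathbb X}+\|h\|_{\mathbb D}\le C\|(\mu-\mathcal L)h\|_{\mathbb X}.$$
By weak compactness, every compact operator $\mathcal K$ defined on $\mathbb D$ satisfies
$$\|\mathcal Kh\|\le\epsilon\|h\|_{\mathbb D}+C_\epsilon\|h\|_{\mathbb X}\qquad\text{for every }\epsilon>0.\tag{2.4}$$
Sectoriality is therefore preserved under compact perturbations, as well as under small ones.

**Theorem 2.5** ([Lu, Sections 8.1–8.3 and Theorem 9.1.2]). *Let $\mathcal O\subset\mathbb D$ be open. Let $F:\mathcal O\to\mathbb X$ be smooth, with $\mathrm dF(U)$ sectorial for all $U\in\mathcal O$.*

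1. *The problem $\dot U=F(U)$, $U(0)=U_0\in\mathcal O$, has a unique solution in $C([0,T];\mathcal O)\cap C^1([0,T];\mathbb X)$. The time $T>0$ is locally uniform in $U_0$, and the solution depends continuously on $U_0$.*
2. *Suppose that $F(\bar U)=0$ and that the spectrum of $\mathrm dF(\bar U)$ lies in $\{\operatorname{Re}\mu\le-2c\}$ with $c>0$. Then solutions starting near $\bar U$ are global, and $\|U(t)-\bar U\|_{\mathbb D}\le Ce^{-ct}\|U_0-\bar U\|_{\mathbb D}$.*

In [Lu], uniqueness is stated in a weighted Hölder class. In Hilbert spaces it holds as stated here. Indeed, for short times the difference $h$ of two solutions satisfies $\|\dot h-\mathrm dF(U_0)h\|_{\mathbb X}\le\epsilon\|h\|_{\mathbb D}$. Maximal $L^2$-regularity [dS] then gives $h=0$.

## 3. Proof of the main results

### 3.1. The Stokes flow and the equation for the angle

From now on $u$ also denotes the trace $u\circ Z$.

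**Proposition 3.1 (Stokes flow).** *Let $\frac12<\nu<\frac32$, $0<\varepsilon,\sigma<\frac12$, and*
$$\max\{1,\nu\}<\beta'<\min\{\nu+\tfrac12,\tfrac32\}.$$
*Let $\theta_0\in H^3_\nu$ be embedded. For $\theta$ near $\theta_0$ in $H^3_\nu$ there are smooth functions $u\in H^3_\sigma$, $r\in H^3_{\beta'}$ and $R_\pm\in\mathbb R$ of $(\theta,\mathbf g)$ with the following properties.*

1. *If $\theta$ is embedded, $u$ is the trace of the velocity in $\Omega_\theta$.*
2. *With $K_\pm=\pm\frac12M_\pm\theta+R_\pm$, we have*
$$u_2=\tfrac1\pi(K_+e_++K_-e_-)+\tfrac12\mathcal S^\circ\theta+r.\tag{3.1}$$
3. *The derivatives $\mathrm d_\theta R_\pm$ extend to smooth functions with values in $(H^2_\varepsilon)^*$.*

This proves (1.5). For $\theta\in\mathcal A_\alpha$ we now define

$$V_\pm=\mp\tfrac12\tan(\pi\gamma_\pm),\qquad \mathbf v=u-\tfrac i\pi(K_+e_++K_-e_-)-V_--\frac{V_+-V_-}{\ell}Z,\qquad v=\mathbf v\cdot n,\tag{3.2}$$

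and

$$\mathcal F(\theta)=\mathcal T(v/J,c),\qquad\text{with $c$ chosen so that }\int\mathcal F(\theta)=-\int\theta .\tag{3.3}$$

There is exactly one such $c$, because $\int\vartheta'=-2\pi$.

**Proposition 3.2 (Equation for the angle).** *The functions $v/E_\gamma\in H^3_\alpha$ and $\mathcal F/E_\gamma\in H^2_{\alpha-1}$ depend smoothly on $(\theta,\mathbf g)\in\mathcal A_\alpha\times\mathbb R^2$. A pair $(a,\theta)$ with the regularity and normalization of Definition 1.1 is a solution if and only if*
$$K_\pm=0,\qquad\theta_t=\mathcal F(\theta),\qquad\dot a=V_- .$$
*In that case $\dot b=V_+$.*

### 3.2. The abstract problem

Let $\mathbb D=H^3_\alpha\times\mathbb R^4$ and $\mathbb X=H^2_{\alpha-1}\times\mathbb R^4$. The embedding $\mathbb D\subset\mathbb X$ is dense and compact.

**Proposition 3.3 (Logarithmic coordinates).** *For every $\theta_0\in\mathcal A_\alpha$ there are an open set $\mathcal O\subset\mathbb D$, a diffeomorphism $\Psi$ of $\mathcal O$ onto a neighbourhood of $\theta_0$, and a smooth map $F:\mathcal O\times\mathbb R^2\to\mathbb X$ with the following properties.*

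1. *If $U\in C([0,T];\mathcal O)\cap C^1([0,T];\mathbb X)$ solves $\dot U=F(U,\mathbf g)$, then $\theta=\Psi(U)$ lies in $C^1([0,T];H^2_\varepsilon)$ for some $\varepsilon>0$, and*
$$\theta_t=\mathcal F(\theta),\qquad \dot K_\pm=-K_\pm,\qquad\frac d{dt}\int\theta=-\int\theta .\tag{3.4}$$
2. *Every solution in the sense of Definition 1.1 with values in $\Psi(\mathcal O)$ arises in this way.*

**Proposition 3.4 (Parabolicity).** *The operator $\mathrm d_UF(U,\mathbf g)$ is sectorial for all $(U,\mathbf g)\in\mathcal O\times\mathbb R^2$.*

**Proposition 3.5 (The drop at rest).** *Let $g>0$. Then $\theta_e\in\mathcal A_\alpha$ for every $\alpha$, with $\gamma=1$. Write $\theta_e=\Psi(U_e)$ in a chart from Proposition 3.3.*

1. *For $\mathbf g=(0,-g)$ we have $F(U_e,\mathbf g)=0$, and $\mathrm d_UF(U_e,\mathbf g)$ has no eigenvalue with $\operatorname{Re}\mu\geq0$.*
2. *Along any smooth family of zeros of $F(\cdot,(g_1,-g))$ through $U_e$, the derivative of $V_-$ at $g_1=0$ is positive and equals $1/\mathcal D$.*

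### 3.3. Conclusion

*Proof of Theorem 1.2.* The necessity of compatibility and statement (3) are contained in Proposition 3.2.

Let $\theta_0$ be compatible. By Propositions 3.3 and 3.4 and Theorem 2.5, the equation $\dot U=F(U,\mathbf g)$ has a local solution with $\Psi(U(0))=\theta_0$. By (3.4), $\theta=\Psi(U)$ stays compatible and normalized. With $a(t)=\int_0^tV_-$, Proposition 3.2 shows that $(a,\theta)$ is a solution. Local uniformity of $T$ and continuous dependence follow from Theorem 2.5.

If two solutions agree at some time, they agree shortly afterwards by Proposition 3.3(2) and Theorem 2.5. By continuity they agree on their common interval of existence. ∎

*Proof of Theorem 1.3.* The operator $\mathcal L=\mathrm d_UF(U_e,(0,-g))$ is sectorial and has compact resolvent. By Proposition 3.5(1), there is $c>0$ such that $(\mu-\mathcal L)^{-1}:\mathbb X\to\mathbb D$ exists and is uniformly bounded for $\operatorname{Re}\mu\geq-2c$.

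The implicit function theorem gives a smooth family of zeros $\bar U(g_1)$ of $F(\cdot,(g_1,-g))$. Applying (3.4) to these constant solutions shows that $\bar\theta=\Psi(\bar U)$ is compatible and normalized. Hence $(V_-t,\bar\theta)$ is a solution, and $V_+=V_-$ because $\ell$ is constant. Proposition 3.5(2) gives $0<\mathcal D<\infty$ and the expansion of $\bar V$.

By a Neumann series, the resolvent bound persists for $\mathrm d_UF(\bar U,\mathbf g)$ when $|g_1|$ is small. Statement (2) now follows from Theorem 2.5(2), (3.4) and (1.6). ∎

*Proof of Corollary 1.4.* No nontrivial combination of $M_+$ and $M_-$ is bounded on $C_c^\infty$ in the norm of $H^2_\varepsilon$ when $\varepsilon<\frac12$. By Proposition 3.1(2) and (3), $(\mathrm dK_-,\mathrm dK_+)$ therefore maps $C_c^\infty$ onto $\mathbb R^2$. Since $\bar\theta$ is compatible, the first claim follows.

Given $V_\pm$, let $\gamma_\pm=1\mp\frac1\pi\arctan(2V_\pm)$ and choose $\alpha$ accordingly. Let $\nu>\frac12$ be smaller than $\gamma$ and than the exponents of $\bar\theta$. Choose $\phi_1,\phi_2\in C_c^\infty$ on whose span $\mathrm dK(\bar\theta)$ is invertible. With $\zeta_R=\chi_+(\cdot-R)+\chi_-(\cdot+R)$, the functions
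$$\theta^R=(1-\zeta_R)\bar\theta+\zeta_RE_\gamma(\chi_+-\chi_-)$$
converge to $\bar\theta$ in $H^3_\nu$ as $R\to\infty$. The implicit function theorem gives coefficients $c_i^R\to0$ such that $K_\pm$ vanish at $\theta^R+c_1^R\phi_1+c_2^R\phi_2$.

These functions satisfy the sign condition of Lemma 2.3 outside a fixed interval. For large $R$ they are therefore embedded, and they belong to $\mathcal A_\alpha$ with exponents $\gamma$. Normalize by a translation and apply Theorem 1.2. ∎

## 4. The Stokes equations in a given drop

In this section we prove Proposition 3.1. After subtracting the hydrostatic pressure $\mathbf g\cdot z$, where $z=x+iy$, the problem reads

$$\Delta u=\nabla p,\quad \operatorname{div}u=0\ \text{ in }\Omega_\theta,\qquad u=0\ \text{ on }(0,\ell),\qquad J\,(2\nabla^su-pI)n=if\ \text{ on }\Gamma,\tag{4.1}$$

with

$$f=\vartheta'\tau+(\mathbf g\cdot Z)Z'=(\mathbf g\cdot Z-\kappa)Z'.\tag{4.2}$$

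By Korn's inequality, (4.1) has at most one weak solution in $H^1\times L^2$.

### 4.1. A representation formula

With $q$ from Lemma 2.3, define the real-linear operator $\mathsf H_qh=Q\partial(q\,\overline{Qh})$.

**Lemma 4.1.** *Let $\theta\in H^3_\nu$ be embedded, where $\nu>\frac12$, and let $0<\sigma<\frac12$. Then $1+\mathsf H_q$ is invertible on $H^1_\sigma$ and on $H^2_\sigma$. For any $f\in H^2_\sigma$, problem (4.1) has a weak solution. Its trace vanishes at $\pm\infty$ and satisfies*

$$u'=\varphi-\tfrac12f,\qquad\text{where }\ \varphi=Q(1+\mathsf H_q)^{-1}Qf .\tag{4.3}$$

*Moreover, $\varphi=P\varrho$ with $\varrho=f-\partial(q\bar\varphi)$.*

*Proof.* Suppose first that $h\in H^2_\sigma$ solves $(1+\mathsf H_q)h=Qf$. Put $\varphi=Qh$ and $\varrho=f-\partial(q\bar\varphi)\in H^1_\sigma$. Then $h=Q\varrho$ and $\varphi=P\varrho$. Let $\Phi$ be holomorphic in $|\operatorname{Im}w|<\pi$ with
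$$\Phi'(w)=\frac1{4\pi}\int\frac{\varrho(\eta)\,d\eta}{\cosh\frac{w-\eta}2}.$$
The Fourier transform of $\Phi'(\cdot+it)$ is $\hat\varrho(k)e^{-tk}/(2\cosh\pi k)$. Thus $\Phi'$ has boundary values $\varphi$ at $t=\pi$ and $\varrho-\varphi$ at $t=-\pi$. It is continuous in $t\in[0,\pi]$ with values in $H^2_\sigma$, and in $t\in[-\pi,0]$ with values in $H^1_\sigma$.

For $z=\omega(w)$ let $\phi(z)=\Phi(w)$ and $\phi^*(z)=\Phi(\bar w)$. The first function is holomorphic and the second is antiholomorphic. Set
$$2u=\phi-\phi^*-2iy\,\overline{\phi_z},\qquad p=-2\operatorname{Re}\phi_z,\qquad \Xi=\phi+\phi^*+2iy\,\overline{\phi_z}.$$
Direct differentiation gives $\operatorname{div}u=0$ and $\Delta u=-2\overline{\phi_{zz}}=\nabla p$. Since $\nabla^su\,n=u_{\bar z}\bar n$, it also gives $(2\nabla^su-pI)n=i\partial_s\Xi$ along any curve with normal $n=i\tau$.

On the wall $u=0$. On $\Gamma$ we have $\Xi'=\varrho+\partial(q\bar\varphi)=f$. Since $2u=2\phi-\Xi$, this yields $u'=\varphi-\frac12f$.

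By (2.2), the function $\operatorname{Im}\omega/\overline{\omega'}$ and its gradient are bounded in $\Sigma$. Hence $\nabla(u\circ\omega)$ and $|\omega'|\,p\circ\omega$ are continuous on $\overline\Sigma$ and are $O(e^{-\sigma|\operatorname{Re}w|})$. It follows that $(u,p)\in H^1\times L^2$ and that $u$ tends to zero at the contact points. Integrating by parts over $\omega(\{|\operatorname{Re}w|<R\})$ and letting $R\to\infty$ shows that $(u,p)$ is a weak solution.

It remains to prove invertibility. By Lemma 2.2, $\mathsf H_q$ maps $H^{3/4}_0$ to $H^2_\sigma$. It is therefore compact on both spaces, and the kernel of $1+\mathsf H_q$ lies in $H^2_\sigma$. For $h$ in this kernel, the construction above gives a weak solution with $f=0$. Then $u=0$, so $Qh=\varphi=0$ and $h=0$. The Fredholm alternative completes the proof. ∎

### 4.2. The proof of Proposition 3.1

We may increase $\sigma$ so that $\sigma>\beta'-\nu$ and $\sigma>\frac12-\varepsilon$.

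*Step 1: smoothness.* By Lemmas 2.2 and 2.3, $\mathsf H_q$ depends smoothly on $\theta\in H^3_\nu$ as an operator on $H^2_\sigma$. It also depends smoothly on $\theta\in H^2_\varepsilon$ as an operator on $H^1_\varepsilon$. Near $\theta_0$, formulas (4.2) and (4.3) therefore define smooth maps

$$H^3_\nu\ni\theta\mapsto\varphi\in H^2_\sigma,\qquad H^2_\varepsilon\ni\theta\mapsto\varphi\in H^1_\varepsilon .\tag{4.4}$$

Since $\int\varphi=\frac12\int\varrho=\frac12\int f$, the primitive $u$ of $\varphi-\frac12f$ that vanishes at $-\infty$ lies in $H^3_\sigma$. This gives (1).

*Step 2: the coefficients.* Define $K_\pm=\operatorname{Re}M_\pm\varrho$. Write $\varrho=-\theta'+\varrho_1$, where
$$\varrho_1=(\theta-\vartheta)'+\vartheta'(\tau+1)+(\mathbf g\cdot Z)Z'-\partial(q\bar\varphi).$$
The first term is a fixed test function, and $\tau+1\in H^3_\nu$. As $M_\pm(-\theta')=\pm\frac12M_\pm\theta$, we have $R_\pm=\operatorname{Re}M_\pm\varrho_1$. Now
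$$\delta\varrho_1=(\tau+1)\delta\theta'+i\tau\vartheta'\delta\theta+\delta\big((\mathbf g\cdot Z)Z'\big)-\partial\big(\delta q\,\bar\varphi+q\,\overline{\delta\varphi}\big).$$
By Lemma 2.3 and (4.4), each term maps $\delta\theta\in H^2_\varepsilon$ boundedly into $H^0_{\sigma+\varepsilon}$, with smooth dependence on $\theta\in H^3_\nu$. Since $\sigma+\varepsilon>\frac12$, this proves (3).

*Step 3: the expansion.* From $u'=P\varrho-\frac12f$ and the definition of $P^\circ$,
$$u_2'=-\tfrac1{2\pi}(K_+e_+-K_-e_-)-\tfrac12\mathcal S^\circ\operatorname{Re}f-\operatorname{Im}P^\circ\partial(q\bar\varphi).$$
The last term lies in $H^2_{\beta'}$, by Lemma 2.2 with $\nu'=\beta'-\nu$.

We have $\vartheta'(\tau+1)\in H^2_{2\nu}\subset H^2_{\beta'}$ and $(\mathbf g\cdot Z)Z'\in E_1\widetilde H^3_{1/2}$. Hence
$$f+\theta'\in\operatorname{span}\{\chi_\pm E_1\}+H^2_{\beta'}.$$
Because $\tan\pi=0$, Lemma 2.1 shows that $\mathcal S^\circ$ maps this space into $H^2_{\beta'}$.

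Finally, $e_\pm'\pm\frac12e_\pm$ and $\mathcal S^\circ\theta'-(\mathcal S^\circ\theta)'$ are test functions. The function $r$ defined by (3.1) therefore has $r'\in H^2_{\beta'}$. It vanishes at $\pm\infty$, so $r\in H^3_{\beta'}$. Each term above depends smoothly on $(\theta,\mathbf g)$ in the indicated space. ∎

## 5. The evolution equation

We work near a given $\theta_0\in\mathcal A_\alpha$ and write $\beta=\gamma+\alpha$. Since $\alpha<\frac12$, we can fix $\nu,\beta',\varepsilon,\sigma$ as in Proposition 3.1 such that, throughout a neighbourhood of $\theta_0$,

$$\nu<\gamma,\qquad \beta<\beta',\qquad\varepsilon<\beta-1,\qquad\sigma>\beta'-\nu .\tag{5.1}$$

On this neighbourhood the inclusion of $\mathcal A_\alpha$ into $H^3_\nu$ is smooth.

### 5.1. The proof of Proposition 3.2

*Step 1: smoothness.* Let $V=V_+\chi_++V_-\chi_-$ and $V_1=(V_+-V_-)/\ell$. By (3.1) and (3.2),
$$v=\big(\tfrac12\mathcal S^\circ\theta+r-V_1y\big)\cos\vartheta-(u_1-V_--V_1x)\sin\vartheta .$$
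Here $1+\cos\vartheta$ and $\sin\vartheta$ lie in $H^3_\nu$, and $\sin\vartheta+\theta\in H^3_{2\nu}$. Also $y\in H^3_{1+\nu}$, while $u_1$ and $V_-+V_1x-V$ lie in $H^3_\sigma$. Therefore

$$v=-\tfrac12\mathcal S^\circ\theta-V\theta+r_1,\tag{5.2}$$

where $r_1\in H^3_{\beta'}$ is a smooth function of $\theta\in H^3_\nu$, $V_\pm$ and $\mathbf g$.

Insert (1.4) into (5.2). By Lemma 2.1(3) and the choice of $V_\pm$, the leading terms cancel:
$$(\tfrac12\mathcal S^\circ+V)(\chi_\pm E_\gamma)\in H^3_{\beta'},\quad\text{smoothly in }\gamma.$$
Division by $E_\gamma$ maps $H^3_{\beta'}$ to $H^3_\alpha$ smoothly in $\gamma$, because $\beta<\beta'$. The remaining term $E_\gamma^{-1}(\frac12\mathcal S^\circ+V)E_\gamma h$ is smooth with values in $H^3_\alpha$, by Lemma 2.1(2). This proves the claim on $v$.

It follows that $J^{-1}v'/E_\gamma\in H^2_{\alpha-1}$ and $v/J\in H^3_\varepsilon$ are smooth. Hence so is $(\mathcal C(v/J)+c)\vartheta'\in H^2_\nu$. Since $\nu>\frac12>\beta-1$, the claim on $\mathcal F$ follows.

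*Step 2: sufficiency.* Apply Lemma 2.4 with $\delta\theta=\theta_t$. The last line of (1.1) is equivalent to

$$JN=\Big(u-\dot a-\frac{\dot b-\dot a}{\ell}Z\Big)\cdot n .\tag{5.3}$$

If $K_\pm=0$ and $\theta_t=\mathcal F(\theta)$, then $JN=v$ by Lemma 2.4(3). Integrating this identity over $\Gamma$ and using (2.3) gives $\dot\ell=V_+-V_-$. With $\dot a=V_-$ we obtain $\dot b=V_+$ and (5.3).

*Step 3: necessity.* Assume (5.3). For $\xi\geq1$ and a continuous function $c_1(t)$, we have
$$JN=v+\tfrac1\pi K_+e^{-\xi/2}\cos\vartheta+(V_+-\dot b)\sin\theta+c_1(Z-\ell)\cdot n .$$
The first and last terms and their derivatives are $o(\theta)$ as $\xi\to+\infty$. Lemma 2.4(1) gives, uniformly in $t$,
$$J\,\partial_t\log\theta=\frac{K_+}{2\pi A_+}e^{(\gamma_+-1/2)\xi}\,(1+o(1))+\gamma_+(\dot b-V_+)+o(1).$$

Suppose that $K_+\ne0$ at some time. On a short time interval and for all large $\xi$, the derivative $\partial_t\log\theta$ then has a fixed sign and modulus at least $ce^{\xi}$. Integration in $t$ contradicts $\log\theta=O(\xi)$. Hence $K_+\equiv0$, and the same argument gives $\dot b\equiv V_+$. The other end is symmetric.

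Thus $N=v/J\in H^3_\varepsilon$ for small $\varepsilon$, and $\theta_t=\mathcal T(v/J,c)$ by Lemma 2.4(2). The normalization identifies $c$ with the constant in (3.3). ∎

### 5.2. The proof of Proposition 3.3

We write the elements of $\mathbb D$ and $\mathbb X$ as $U=(L'',L(0),L'(0),m_-,m_+)$ and identify them with pairs $(L,m)$. By Hardy's inequality,
$$U\in\mathbb D\iff L\in H^5_\alpha\oplus\operatorname{span}\{\chi_\pm,\xi\chi_\pm\},\qquad U\in\mathbb X\iff L\in H^4_{\alpha-1}.$$
Put
$$\Theta=\chi_+e^L-\chi_-e^{-L},\qquad W=\frac{\partial\Theta}{\partial L}=\chi_+e^L+\chi_-e^{-L}>0 .$$
Choose $\psi_\pm\in C_c^\infty$ with $M_\pm\psi_\pm=1$ and $M_\pm\psi_\mp=0$. With a test function $\phi_0$ to be chosen below, define

$$\Psi(U)=m_+\psi_++m_-\psi_-+(\partial^2-\tfrac14)(\Theta+\phi_0).\tag{5.4}$$

*The chart.* The functionals $M_\pm$ annihilate $(\partial^2-\frac14)H^5_\nu$. For $\theta\in\mathcal A_\alpha$, the equation $\Psi(U)=\theta$ is therefore solved by

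$$m_\pm=M_\pm\theta,\qquad\Theta=\mathcal G(\theta-m_+\psi_+-m_-\psi_-)-\phi_0 .\tag{5.5}$$

Let $B_\pm=A_\pm/(\gamma_\pm^2-\frac14)>0$. Subtract $(\partial^2-\frac14)\big(E_\gamma(B_+\chi_+-B_-\chi_-)\big)$ from the argument of $\mathcal G$. What remains lies in $H^3_\beta$ and is annihilated by $M_\pm$, so $\mathcal G$ acts on it as $\mathcal G^\circ$. By Lemma 2.1(2),
$$\Theta=E_\gamma(B_+\chi_+-B_-\chi_-+h_1),$$
where $h_1\in H^5_\alpha$ depends smoothly on $\theta\in\mathcal A_\alpha$.

Choose $\phi_0$ so that $\pm\Theta>0$ on $\{\pm\xi\geq1\}$ when $\theta=\theta_0$. This remains true near $\theta_0$. It is exactly the condition under which $\Theta$ determines $L$ pointwise, and the inverse function is smooth. For $\xi\geq1$,
$$L=\log B_+-\gamma_+\xi+\log(1+h_1/B_+),$$
and similarly for $\xi\le-1$. Hence $U\in\mathbb D$ depends smoothly on $\theta$. Reading these formulas backwards shows that $\Psi$ is a local diffeomorphism. They also show that $\log(W/E_\gamma)\in\widetilde H^5_\alpha$ is smooth in $U$.

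*The vector field.* With $\theta=\Psi(U)$, define $F=(F_L,F_-,F_+)$ by

$$F_\pm=\mp2\big(\mathrm d_\theta R_\pm[\mathcal F]+K_\pm\big),\qquad F_L=W^{-1}\mathcal G\big(\mathcal F-F_+\psi_+-F_-\psi_-\big).\tag{5.6}$$

By Proposition 3.2 and (5.1), $\mathcal F$ is smooth with values in $H^2_\varepsilon$. So $F_\pm$ are smooth by Proposition 3.1(3). Since $0<\beta-1<\frac12$, the operator $E_\gamma^{-1}\mathcal GE_\gamma$ maps $H^2_{\alpha-1}$ to $H^4_{\alpha-1}$, smoothly in $\gamma$. Thus $F$ is smooth with values in $\mathbb X$.

*Equivalence.* If $\dot U=F(U,\mathbf g)$, differentiating (5.4) gives $\theta_t=\mathcal F(\theta)$, which is continuous in $H^2_\varepsilon$. By Proposition 3.1(3), the chain rule applies to $R_\pm$ along curves in $C([0,T];H^3_\nu)\cap C^1([0,T];H^2_\varepsilon)$. Hence
$$\dot K_\pm=\pm\tfrac12\dot m_\pm+\mathrm d_\theta R_\pm[\theta_t]=-K_\pm .$$
Together with (3.3), this proves (3.4).

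Conversely, a solution satisfies $\theta_t=\mathcal F(\theta)$ and $m_\pm=\mp2R_\pm$, by Proposition 3.2. Thus $\dot m_\pm=F_\pm$. Differentiating (5.5) gives $L_t=F_L$ pointwise. As $F(U,\mathbf g)$ is continuous in $\mathbb X$, we conclude that $U\in C^1([0,T];\mathbb X)$. ∎

## 6. Sectoriality of the linearization

In this section we prove Proposition 3.4. We write $\simeq$ for equality modulo compact operators between the spaces under consideration.

### 6.1. The principal part

**Lemma 6.1.** *Let $\theta\in\mathcal A_\alpha$, and consider variations $\delta\theta\in H^3_\beta$, which leave $A$ and $\gamma$ unchanged. There is a real function $Y\in\widetilde H^3_0$ with $Y(\pm\infty)=V_\pm$ such that*
$$\mathrm d\mathcal F\simeq-J^{-1}\big(\tfrac12\mathcal S^\circ+Y\big)\partial\qquad\text{as operators }H^3_\beta\to H^2_{\beta-1}.$$

*Proof. Step 1: the velocity.* By Lemma 4.1,
$$\delta u'=-\tfrac i2\mathcal S\,\delta f-P\partial(q\,\overline{\delta\varphi})-P\partial(\delta q\,\bar\varphi).$$
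We regard these terms as operators from $H^3_\beta$ to the unweighted space $H^2$. By (4.2) and Lemma 2.3, $\delta f\simeq(\tau\delta\theta)'$. The second term is compact by Lemma 2.2, because $\delta\varphi=Q\,\delta h$ with $\delta h$ bounded in $H^2_\sigma$.

For the third term, note that
$$\delta q=2i\,\delta y/\overline{Z'}-q\,\overline{\delta\log Z'}.$$
Here $\delta y$ is bounded in $H^4_{1+\nu}$, and $\delta\log Z'=(\mathcal C+i)\delta\theta+\text{const}$. The operator $\mathcal C-\mathcal S$ has the smooth bounded kernel $\frac1{2\pi}\tanh\frac{\xi-\eta}4$. Moreover $\mathcal S+i=2iP$ and $\overline{P\delta\theta}=(1-P)\delta\theta$. Thus
$$\delta q\simeq2iq(1-P)\delta\theta\qquad\text{with values in }H^3 .$$

Write $\varphi=Qh$. By Lemma 2.2, the third term depends continuously on $h\in H^{3/4}$ in operator norm. To prove its compactness we may therefore assume $h\in C_c^\infty$. Then $e=2iq\,\overline{Qh}\in H^3$, and
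$$Pe(1-P)\simeq eP(1-P)\simeq0\qquad\text{on }H^3,$$
by Lemma 2.1(4) and because $P(1-P)$ is smoothing.

We conclude that, with values in $H^3$ of any bounded interval,

$$\delta u\simeq-\tfrac i2\mathcal S(\tau\delta\theta)\simeq-\tfrac12n\,\mathcal S^\circ\delta\theta .\tag{6.1}$$

*Step 2: the normal velocity.* Let $Y_0=\mathbf v\cdot\tau$, so that $Y_0-V\in H^3_\sigma$. We have $\delta n=-\tau\delta\theta$, and $\delta Z$ is bounded in $H^4_{\rm loc}$. By (3.2) and (6.1), the operator $\mathrm dv+\frac12\mathcal S^\circ+Y_0$ is compact with values in $H^3$ of any bounded interval. By (5.2) it is also bounded from $H^3_\beta$ to $H^3_{\beta'}$. Since $\beta'>\beta$, it is compact on $H^3_\beta$.

*Step 3.* Write $\mathcal F=J^{-1}v'+G_1\vartheta'$ with $G_1=\mathcal C(v/J)+c$. The variations $\delta\log J$ and $\delta G_1$ are bounded in $\widetilde H^3_\varepsilon$, which embeds compactly into $\widetilde H^2_0$. They multiply fixed elements of $H^2_{\beta-1}$, so their contributions are compact. The commutators of $\partial$ with $\mathcal S^\circ$ and $Y_0$ are compact as well. The lemma follows with $Y=Y_0-JG_1$. ∎

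Now restrict $\mathrm d_UF$ to the variations with $\delta m=0$ and $\delta L\in H^5_\alpha$. These form a closed subspace of finite codimension in $\mathbb D$. On it, $\delta\theta=(\partial^2-\frac14)(W\delta L)\in H^3_\beta$ and $\delta L=\mathcal I\,\delta L''$, where
$$\mathcal Ih=\chi_+\int_\xi^\infty(\eta-\xi)h\,d\eta+\chi_-\int_{-\infty}^\xi(\xi-\eta)h\,d\eta$$
maps $H^3_\alpha$ to $H^5_\alpha$. In (5.6), the variation of $W^{-1}$ contributes $-(\Theta/W)F_L\,\delta L$, which is compact. The variations of $F_\pm$ have finite rank. Hence $\mathrm d_UF\simeq\operatorname{diag}(\mathcal L_1,0)$ from $\mathbb D$ to $\mathbb X$, where

$$\mathcal L_1=-\partial^2\,W^{-1}\,\mathcal G\,J^{-1}\big(\tfrac12\mathcal S^\circ+Y\big)\,\partial\,(\partial^2-\tfrac14)\,W\,\mathcal I:\ H^3_\alpha\to H^2_{\alpha-1}.\tag{6.2}$$

It suffices to prove that $\mathcal L_1$ is sectorial.

### 6.2. The model operator at a contact point

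We consider the end $+\infty$ and drop the index $+$. In (6.2), replace $W$, $J$ and $Y$ by their leading terms $Be^{-\gamma\xi}$, $J_\infty e^{-\xi}$ and $V=-\frac12\tan\pi\gamma$. Replace $\mathcal I$ and $\mathcal S^\circ$ by the convolution operators with which they agree on $\{\xi\geq1\}$.

The resulting operator $\mathcal L^0_{\infty}$ maps $e^{-(\lambda-\gamma)\xi}$, with $\operatorname{Re}\lambda=\beta$, to

$$J_\infty^{-1}\,\frac{(\lambda-\gamma-1)^2}{(\lambda-\gamma)^2}\cdot\frac{\lambda^2-\frac14}{(\lambda-1)^2-\frac14}\cdot\lambda\big(V+\tfrac12\tan\pi\lambda\big)\;e^{-(\lambda-\gamma-1)\xi}.\tag{6.3}$$

**Lemma 6.2.** *The operator $\mathcal L^0_\infty$ is sectorial on $\mathbb X_\infty=e^{-(\alpha-1)\xi}H^2(\mathbb R)$ with domain $\mathbb D_\infty=\mathbb X_\infty\cap e^{-\alpha\xi}H^3(\mathbb R)$.*

*Proof.* We may assume $J_\infty=1$.

*Step 1: transformation.* Let $\hat h(\lambda)=\lambda^2\int e^{(\lambda-\gamma)\xi}h\,d\xi$. The closure of the strip $\mathfrak S=\{\beta-1<\operatorname{Re}\lambda<\beta\}$ does not contain $0$. By the Paley–Wiener theorem, the transform identifies $\mathbb X_\infty$ with $L^2$ on the left boundary line. It identifies $\mathbb D_\infty$ with those functions in the Hardy space of $\mathfrak S$ for which $\lambda\hat h$ is square integrable on the right boundary line. By (6.3),
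$$\widehat{\mathcal L^0_\infty h}(\lambda-1)=\mathsf b(\lambda)\hat h(\lambda)\qquad\text{for }\operatorname{Re}\lambda=\beta,$$
where
$$\mathsf b=\Upsilon\cdot\big(V+\tfrac12\tan\pi\lambda\big),\qquad \Upsilon=\frac{(\lambda-\gamma-1)^2(\lambda-1)^2(\lambda+\frac12)}{(\lambda-\gamma)^2\,\lambda\,(\lambda-\frac32)}=\lambda-2+O(|\lambda|^{-1}).$$

*Step 2: a comparison operator.* For large $M$, the function
$$\mathsf b_0(\lambda)=V(\lambda-2)-\tfrac12\sqrt{M^2-(\lambda-2)^2}$$
is holomorphic in $0\le\operatorname{Re}\lambda\le2$ and satisfies there
$$c(1+|\lambda|)\le-\operatorname{Re}\mathsf b_0\le|\mathsf b_0|\le C(1+|\lambda|).$$
Let $\mathcal B$ be the operator obtained by replacing $\mathsf b$ with $\mathsf b_0$. Write $\hat h(\lambda)=\int e^{(\lambda-\beta+1)\xi}\phi\,d\xi$. Then $\mathcal B$ acts on $L^2(\mathbb R)$ by
$$\mathcal B\phi=\mathsf b_0(\beta-\partial)(e^\xi\phi),\qquad\text{with domain }\{\phi\in L^2:e^\xi\phi\in H^1\}.$$
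Its graph norm is equivalent to the natural norm of this domain, and $C_c^\infty$ is dense in the domain. On $C_c^\infty$ we have $\mathcal B=e^{\xi/2}\mathsf b_0(\beta-\frac12-\partial)e^{\xi/2}$. By Plancherel's theorem, the numerical range of $-\mathcal B$ lies in a sector of half-angle less than $\frac\pi2$ about the positive axis.

Suppose that $\phi\in L^2$ is orthogonal to the range of $1-\mathcal B$. Then $\mathsf b_0(\beta+\partial)\phi=e^{-\xi}\phi$ in the sense of distributions. Since $1/\mathsf b_0$ is holomorphic and $O(|\lambda|^{-1})$ in $\overline{\mathfrak S}$, shifting the line of integration gives
$$e^\xi\phi=\mathsf b_0(\beta-1+\partial)^{-1}\phi\in H^1 .$$
Thus $\phi$ is in the domain, and $\operatorname{Re}\langle(1-\mathcal B)\phi,\phi\rangle=0$ forces $\phi=0$. The range is closed, so $1-\mathcal B$ is onto. Together with the bound on the numerical range, this shows that $\mathcal B$ is sectorial.

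*Step 3: the winding number.* Recall that $\frac12<\gamma<\beta<\frac32$ and $1<\beta<\gamma+1$. At $\lambda=\beta$ we have $\Upsilon<0$ and
$$V+\tfrac12\tan\pi\beta=\tfrac12(\tan\pi\beta-\tan\pi\gamma)>0 .$$

Let $\lambda$ move from $\beta$ to $\beta+i\infty$. The argument of $\lambda-c$ changes by $\frac\pi2$ if $c<\beta$, and by $-\frac\pi2$ if $c>\beta$. Hence $\arg\Upsilon$ changes by $-\frac\pi2$. The factor $V+\frac12\tan\pi\lambda$ stays in the upper half-plane, so its argument changes by $\arg(V+\frac i2)\in(0,\pi)$.

It follows that $\mathsf b$ has no zero on this half-line, and that $\arg(-\mathsf b)$ runs from $0$ to a limit in $(-\frac\pi2,\frac\pi2)$. The same holds on the lower half-line by conjugation, and it holds for $\mathsf b_0$ because $\operatorname{Re}\mathsf b_0<0$. Both $\mathsf b$ and $\mathsf b_0$ equal $(\lambda-2)(V\pm\frac i2)+O(|\lambda|^{-1})$ as $\operatorname{Im}\lambda\to\pm\infty$.

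Therefore $\mathsf b/\mathsf b_0=e^{\mathsf r}$ on $\operatorname{Re}\lambda=\beta$, with a Lipschitz function $\mathsf r=O(|\lambda|^{-2})$.

*Step 4: similarity.* For $\lambda\in\mathfrak S$ put
$$\Lambda(\lambda)=\exp\Big(\frac1{2i}\int_{\beta-i\infty}^{\beta+i\infty}\cot\big(\pi(\zeta-\lambda)\big)\,\mathsf r(\zeta)\,d\zeta\Big).$$
Since $\mathsf r$ is integrable and Lipschitz, the exponent is bounded and continuous up to the boundary. The Plemelj formula and the periodicity of the cotangent give
$$\Lambda(\lambda)/\Lambda(\lambda-1)=\mathsf b(\lambda)/\mathsf b_0(\lambda)\qquad\text{for }\operatorname{Re}\lambda=\beta .$$
Multiplication by $\Lambda$ is thus an automorphism of both transformed spaces, and $\Lambda\mathcal L^0_\infty=\mathcal B\Lambda$. The lemma follows from Step 2. ∎

The reflection $\xi\mapsto-\xi$ turns the model operator at $-\infty$ into one of the same form, with $V=-V_-=-\frac12\tan\pi\gamma_-$. It is therefore sectorial as well.

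### 6.3. The proof of Proposition 3.4

Every factor in (6.2) commutes with cut-offs modulo compact operators between the spaces on which it acts. This is clear for derivatives and multiplications, and it is Lemma 2.1(4) for $\mathcal S^\circ$. It holds for $\mathcal G$ and $\mathcal I$ because they invert differential operators up to finite rank. The same applies to the factors of the model operators.

For $\xi_0\in\mathbb R$ put
$$\mathcal L^0_{\xi_0}=-J(\xi_0)^{-1}\big(\tfrac12|\partial|+Y(\xi_0)\partial\big),\qquad \mathbb D_{\xi_0}=H^3(\mathbb R),\quad\mathbb X_{\xi_0}=H^2(\mathbb R).$$
This operator is sectorial by Plancherel's theorem.

We claim that for each $\xi_0\in[-\infty,\infty]$ there is a cut-off $\zeta$, equal to one near $\xi_0$, such that
$$\mathcal L_{\xi_0}=\mathcal L^0_{\xi_0}+\zeta(\mathcal L_1-\mathcal L^0_{\xi_0})\zeta$$
is sectorial. It suffices to write the second term as the sum of a compact operator and an operator of arbitrarily small norm.

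For $\xi_0=\pm\infty$, take $\zeta=\chi_\pm(\cdot\mp R)$ and insert the cut-offs $\chi_\pm(\cdot\mp(R-2))$ between the factors. On their support, the nonlocal factors of $\mathcal L_1$ and $\mathcal L^0_{\xi_0}$ coincide. The relative errors in $W$ and $J$ and the error in $Y$ tend to zero there in $H^5$, $H^3$ and $H^3$, respectively, as $R\to\infty$. This gives the required decomposition.

For finite $\xi_0$, take $\zeta$ with small support and $0\le\zeta\le1$. Commuting the factors in (6.2) gives
$$\zeta(\mathcal L_1-\mathcal L^0_{\xi_0})\zeta\simeq e_1|\partial|+e_2\partial,$$
where $e_1,e_2\in H^3$ have compact support and small supremum norm. On $H^2$ we have $e_i\simeq(1-\partial^2)^{-1}e_i(1-\partial^2)$, and the latter operator has norm at most $C\|e_i\|_\infty$. This proves the claim.

Choose finitely many points $\xi_j\in[-\infty,\infty]$ and cut-offs $\zeta_j$ with $\sum\zeta_j^2=1$, each supported where the corresponding $\zeta$ equals one. The operators
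$$\zeta_j\mathcal L_1-\mathcal L_{\xi_j}\zeta_j\qquad\text{and}\qquad\mathcal L_1\zeta_j-\zeta_j\mathcal L_{\xi_j}$$
are compact. Apply the resolvent estimate for $\mathcal L_{\xi_j}$ to $\zeta_jh$, sum over $j$, and absorb the errors using (2.4). This gives the resolvent estimate for $\mathcal L_1$. Again by (2.4),
$$(\mu-\mathcal L_1)\sum_j\zeta_j(\mu-\mathcal L_{\xi_j})^{-1}\zeta_j\longrightarrow1$$
in operator norm as $\operatorname{Re}\mu\to\infty$. Hence $\mu-\mathcal L_1$ is onto when $\operatorname{Re}\mu$ is large. ∎

## 7. The drop at rest

In this section we prove Proposition 3.5.

### 7.1. The shape and its second variation

For $p>2\sqrt g$ let
$$\kappa(\vartheta)=\big(p^2-2g(1+\cos\vartheta)\big)^{1/2},\qquad Z=\int_\vartheta^\pi\frac{e^{i\vartheta_1}}{\kappa(\vartheta_1)}\,d\vartheta_1,\qquad|\vartheta|\le\pi .$$
Then $\kappa+gy=p$. An integration by parts gives $\ell=g\int_{-\pi}^\pi\kappa^{-3}\sin^2\vartheta\,d\vartheta>0$. The curve and the segment $(0,\ell)$ thus bound a convex drop at rest, of area
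$$\mathfrak a(p)=\int_{-\pi}^\pi p\,\kappa^{-3}\sin^2\vartheta\,d\vartheta .$$
Since $\partial_p(p\kappa^{-3})=\kappa^{-5}(\kappa^2-3p^2)<0$, we have $\mathfrak a'<0$. The area decreases from $\infty$ to $0$. We define $\Omega_e$ by the value $p_e$ with $\mathfrak a(p_e)=1$.

The boundary of $\Omega_e$ is of class $C^{1,1}$. Let $\omega:\Sigma\to\Omega_e$ be a conformal map that sends $\mathbb R$ onto $(0,\ell)$. By the Kellogg–Warschawski theorem [Po, Chapter 3], $|\omega'|\asymp e^{-|\operatorname{Re}w|}$ and $\arg\omega'$ is bounded. Hence $\omega$ is given by (1.3), and $\theta_e\in H^1_\sigma$ for all $\sigma<1$.

Iterating the identities $\vartheta'=-\kappa(\vartheta)J$ and $(\log J)'=\mathcal C\vartheta'$ with Lemma 2.1(1) shows that $\vartheta'/E_1\in\widetilde H^j_\sigma$ for all $j$ and all $0<\sigma<1$. The limits of $\vartheta'/E_1$ are negative. Thus $\theta_e\in\mathcal A_\alpha$ with $\gamma=1$. Since $u=0$ and $\theta_e$ is normalized, the quantities $K_\pm$, $V_\pm$, $v$, $c$ and $F$ all vanish.

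A normal displacement $\eta$ of $\Gamma_e$ changes $\kappa+gy$, to first order, by
$$\mathcal J\eta=-\partial_s^2\eta-\kappa^2\eta+gn_2\eta .$$

**Lemma 7.1.** *Let $\eta\in H^2\cap H^1_0(\Gamma_e)$ have mean zero. Then $\int\bar\eta\,\mathcal J\eta\,ds\ge0$. If $\mathcal J\eta$ is constant, then $\eta$ is a multiple of $n_1$.*

*Proof.* Translation invariance gives $\mathcal Jn_1=0$. The function $n_1=-\sin\vartheta$ vanishes at the endpoints and has exactly one interior zero. By Sturm's theorem, the Dirichlet realization of $\mathcal J$ has exactly one negative eigenvalue, and its kernel is spanned by $n_1$.

The function $\eta_0=\partial_pZ\cdot n$ vanishes at the endpoints and satisfies $\mathcal J\eta_0=1$ and $\int\eta_0\,ds=\mathfrak a'(p_e)<0$. Thus $\eta_0$ is a negative direction of the quadratic form of $\mathcal J$. With respect to this form it is orthogonal to all functions of mean zero. There is no second negative direction, so the inequality follows.

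If $\mathcal J\eta=c_0$, then $\eta=c_0\eta_0+c_1n_1$. Taking the mean gives $c_0=0$. ∎

### 7.2. The proof of Proposition 3.5

*Step 1: the linearized problem.* Consider a variation $(\delta U,\delta g_1)$ at the drop at rest that satisfies

$$\delta K_\pm=0,\qquad\delta\mathcal F=\mu\,\delta\theta .\tag{7.1}$$

When $\mu$ is complex, we regard $u$ and $Z$ as $\mathbb R^2$-valued and complexify. Put $\eta=\delta Z\cdot n$. This function is bounded, vanishes at the contact points, and has mean zero by (2.3).

A constant normal traction produces no flow. In (4.3) we may therefore replace $f$ by
$$f+p_eZ'=(p_e+\mathbf g\cdot Z-\kappa)Z'$$
without changing $u$. This datum vanishes at the drop at rest. Its variation is $(\delta g_1\,x-\mathcal J\eta)Z'$ and lies in $H^2_\nu$, with $\frac12<\nu<1$.

Two things follow. First, $\mathcal J\eta\in L^2(\Gamma_e)$, so $\eta\in H^2\cap H^1_0(\Gamma_e)$. Secondly, $\delta u$ is the trace of the Stokes flow in $\Omega_e$ that vanishes on the wall and has traction $(\delta g_1\,x-\mathcal J\eta)n$. We denote this flow by $\delta u$ as well.

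Since $v$ and $c$ vanish at rest, $\delta\mathcal F=\mathcal T(\delta v/J,\delta c)$. Lemma 2.4(3) and (7.1) give
$$\mu\Big(\delta Z-\frac{\delta\ell}\ell Z\Big)\cdot n=\delta u\cdot n-\delta V_-\,n_1-\frac{\delta V_+-\delta V_-}\ell\,Z\cdot n .$$
Integrating over $\Gamma_e$ and using (2.3) shows that the terms containing $Z\cdot n$ cancel. Thus

$$\delta u\cdot n=\mu\eta+\delta V_-\,n_1,\qquad 2\int_{\Omega_e}|\nabla^s\delta u|^2=\int_{\Gamma_e}(\delta g_1\,x-\mathcal J\eta)\,\overline{(\mu\eta+\delta V_-n_1)}\,ds .\tag{7.2}$$

Note also that $\int n_1\mathcal J\eta\,ds=0$.

*Step 2: eigenvalues.* Let $\mathrm d_UF\,\delta U=\mu\,\delta U$ with $\operatorname{Re}\mu\geq0$, and let $\delta g_1=0$. Linearizing (5.6) and (3.3) gives
$$\delta\mathcal F=\mu\,\delta\theta,\qquad(\mu+1)\,\delta K_\pm=0,\qquad(\mu+1)\int\delta\theta=0 .$$
In particular (7.1) holds, and (7.2) becomes
$$2\int_{\Omega_e}|\nabla^s\delta u|^2=-\bar\mu\int_{\Gamma_e}\bar\eta\,\mathcal J\eta\,ds .$$
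By Lemma 7.1 and Korn's inequality, $\delta u=0$. The associated pressure is then constant, and hence so is $\mathcal J\eta$. Lemma 7.1 gives $\eta=c_1n_1$.

This last relation holds separately for the real and imaginary parts of $\delta\theta$, so we may take $\delta\theta$ and $c_1$ real. The function $G=(\delta\omega-c_1)/\omega'$ is holomorphic in $\Sigma$, real on both boundary lines, and $O(e^{|\operatorname{Re}w|})$. By reflection it extends to an entire $2\pi i$-periodic function. Hence $G=c_0+c_+e^w+c_-e^{-w}$.

As in Lemma 2.4, $\delta\theta=G\vartheta'$ on $\mathbb R+i\pi$. Now $\delta\theta$ tends to zero at $\pm\infty$, while $e^{|\xi|}\vartheta'$ has nonzero limits. So $c_\pm=0$. Finally, $\int\delta\theta=0$ gives $c_0=0$. Thus $\delta\theta=0$ and $\delta U=0$, which proves (1).

*Step 3: the speed.* Along a family of zeros of $F$ we have $K_\pm=0$ and $\mathcal F=0$, by (3.4). The derivative of the family therefore satisfies (7.1) with $\mu=0$ and $\delta g_1=1$. By (7.2) and (2.3),
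$$\delta u\cdot n=\delta V_-\,n_1,\qquad2\int_{\Omega_e}|\nabla^s\delta u|^2=\delta V_- .$$

If $\delta V_-$ were zero, then $\delta u=0$ and $x-\mathcal J\eta$ would be constant. This is impossible, because $\int(x-\mathcal J\eta)n_1\,ds=1$ and $\int n_1\,ds=0$. Hence $\delta V_->0$.

The field $\delta u/\delta V_-$ is admissible in the definition of $\mathcal D$. It solves the Stokes equations with zero tangential stress on $\Gamma_e$, so it is the minimizer. Therefore $(\delta V_-)^2\,\mathcal D=\delta V_-$, which proves (2). ∎
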